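\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem*{corol}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{que}[theorem]{Question}
\newtheorem*{question}{Question}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathcal E}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\inp}{\operatorname{in}}
\newcommand{\out}{\operatorname{out}}

\begin{document}

\title[F\o lner functions and amenable Higman embeddings]{F\o lner functions and a Higman embedding theorem for amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
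We prove that every finitely generated recursively presented amenable group embeds in a finitely presented amenable group. It follows that no recursive function bounds the F\o lner functions of all finitely presented amenable groups, and that there is such a group whose amenability cannot be proved in Peano Arithmetic. This settles a question of Gromov that Cavaleri had answered in part. We also show that amenability of finite presentations is $\Pi^0_2$-complete and that every recursively presented amenable group has computable F\o lner sets, which answers two questions of Cavaleri.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines the finitely generated subgroups of finitely presented amenable groups, and draws consequences for F\o lner functions and effective amenability.

Let $G$ be a group with a finite generating set $S$, and let $n\geq1$. A non-empty finite set $\Omega\subset G$ is \emph{$n$-F\o lner} if $|\Omega\setminus s\Omega|\leq|\Omega|/n$ for all $s\in S$. The \emph{F\o lner function} $F_{G,S}(n)$ is the least size of such a set, and $G$ is amenable exactly when all its values are finite. We call a group \emph{recursively presented} if it has finitely many generators and a recursively enumerable set of defining relators.

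F\o lner functions of finitely generated amenable groups can grow arbitrarily fast, by a theorem of Erschler \cite{Ers}; see also \cite{Gro,OO,BZ}. For finitely presented groups Gromov asked the following, which we paraphrase.

\begin{question}[{\cite[p.~578]{Gro}}]
Does a single recursive function bound the asymptotic growth of the F\o lner functions of all finitely presented amenable groups? Or is there such a group whose F\o lner function grows so fast that Arithmetic cannot prove its amenability?
\end{question}

Cavaleri \cite[Theorem A]{Cav} showed that each recursively presented amenable group has a recursive bound of its own. He also showed that, for any recursively enumerable family of presentations of such groups, one recursive function eventually dominates each of their F\o lner functions. Duda and Ivanov \cite{DI} extended the first statement to groups that are not finitely generated. These results leave the existence of a universal bound open. We decide it by means of an embedding theorem.

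For a group $H$, let $\E(H)$ be the smallest class of groups that contains $H$, the finite groups and the abelian groups, and is closed under subgroups, quotients, extensions and directed unions. If $H$ is amenable, or elementary amenable, or has no non-abelian free subgroup, then every group in $\E(H)$ has the same property.

\begin{theo}\label{A}
Every recursively presented group $H$ embeds in a finitely presented group $G\in\E(H)$. In particular, a finitely generated group is a subgroup of a finitely presented amenable group if and only if it is amenable and recursively presented. The same holds with ``amenable'' replaced by ``elementary amenable'' or by ``without non-abelian free subgroups''.

For each fixed number of generators, a finite presentation of $G$ can be computed from an algorithm listing defining relators of $H$.
\end{theo}

Higman's theorem \cite{Hig} provides a finitely presented overgroup, but its usual proofs create free subgroups, as Olshanskii and Sapir point out in \cite{OS}. Amenable overgroups were known in special cases. Baumslag \cite{Bau2} and Remeslennikov \cite{Rem} treated metabelian groups, and Grigorchuk \cite{Gri} treated his group of intermediate growth, whose relators arise by iterating an endomorphism (see also \cite{Bar}).

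Theorem \ref{A} shows that Cavaleri's recursive bound is optimal, even for finitely presented groups.

\begin{theo}\label{B}
For every recursive function $g\colon\N\to\N$ there is a finitely presented elementary amenable group $G$ such that, for every finite generating set $S$,
$$F_{G,S}(n)>g(n)\quad\text{for all large }n.$$
The same inequality holds for every finitely generated group containing $G$.
\end{theo}

Cavaleri asked whether the finitely, or recursively, presented amenable groups can be recursively enumerated \cite[Question 6.1]{Cav}. Eagle, Goldbring, McNicholl and Miller \cite[Theorem 6.5]{EGMM} proved that amenability is $\Pi^0_2$-complete for effectively given countable groups, using groups that are not finitely generated. We obtain this for finite presentations.

\begin{theo}\label{C}
The set of finite presentations of amenable groups is $\Pi^0_2$-complete.
\end{theo}

An enumeration is impossible even up to embedding, and Gromov's second alternative holds.

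\begin{corol}
\textup{(i)} Given a recursively enumerable family of recursive presentations of amenable groups, some finitely presented elementary amenable group embeds in no member of the family. In particular, there is no universal finitely presented amenable group.

\textup{(ii)} Let $\mathsf T$ be a recursively axiomatized theory whose $\Pi^0_2$ theorems are true, for instance Peano Arithmetic. There is a finitely presented elementary amenable group none of whose finite presentations can be proved amenable in $\mathsf T$.
\end{corol}

Our last result goes in the positive direction. A group has \emph{computable F\o lner sets} \cite{Cav0} if some algorithm, given $n$, outputs a finite set of words whose image in the group is $n$-F\o lner. This was known for amenable groups with solvable word problem, for the Kharlampovich groups and for certain extensions \cite{Cav0}. For general recursively presented amenable groups, the algorithms of \cite{Cav,DI} give a set whose image only \emph{contains} a F\o lner set. The next theorem answers \cite[Question 6.3]{Cav}.

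\begin{theo}\label{D}
Every recursively presented amenable group has computable F\o lner sets, uniformly in the presentation. In the notation of \cite[Theorem C]{Cav}, $\mathcal C_{CF}=\mathcal C_A$.
\end{theo}

The proof of Theorem \ref{A} applies one construction three times. The construction is a variant of a permutational wreath product over a group of piecewise translations. These groups are finitely presented by a theorem of Bieri and Sach \cite{BS}, which is our main external input. We also borrow several ideas. The orbit counting in Lemma \ref{fp} is that of Cornulier \cite{Cor}. Counter machines were used to build finitely presented solvable groups by Kharlampovich \cite{Kha}, and we make them reversible by the tree traversal of Lange, McKenzie and Tapp \cite{LMT}. Lemma \ref{baum} is Baumslag's trick \cite{Bau1}. Theorem \ref{D} rests on an averaged form of a lemma of Petridis \cite{Pet}.

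\medskip
The sections are as follows.
\begin{itemize}
\item Section \ref{prel} describes piecewise translations and their action on points and rays.
\item Section \ref{rays} introduces ray extensions and studies their quotients.
\item Section \ref{mach} realizes recursive injections as first return maps.
\item Section \ref{emb} proves Theorem \ref{A}.
\item Section \ref{comp} proves Theorem \ref{D}, independently of the earlier sections.
\item Section \ref{fol} proves Theorems \ref{B} and \ref{C} and the Corollary.
\item Section \ref{fin} lists what remains open.
\end{itemize}

\section{Preliminaries}\label{prel}

We write $\N=\{0,1,\dots\}$, $[h]=\{1,\dots,h\}$, $a^b=b^{-1}ab$ and $[a,b]=a^{-1}b^{-1}ab$. Permutations act on the left.

Let $X_{d,h}=\N^d\times[h]$. The sets $\N^d\times\{q\}$ are its \emph{sheets}, and $e_1,\dots,e_d$ is the standard basis of $\Z^d$. A \emph{box} is a set $I_1\times\dots\times I_d\times\{q\}$, where each $I_j$ is a singleton or a half-line $\{m,m+1,\dots\}$. Its \emph{dimension} is the number of half-lines. The finite unions of boxes form a Boolean algebra, and each of them is a finite disjoint union of boxes.

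A partial map of $X_{d,h}$ is a \emph{piecewise translation} if its domain is a finite disjoint union of boxes, on each of which it has the form $(v,q)\mapsto(v+v_0,q')$. Compositions of such maps, and inverses of injective ones, are again piecewise translations. Those that are permutations of $X_{d,h}$ form a group $P_{d,h}$.

\begin{theorem}[Bieri--Sach {\cite[Theorem B of the arXiv version]{BS}}]\label{BSthm}
The group $P_{d,h}$ is of type $F_{h-1}$. In particular, it is finitely presented if $h\geq3$.
\end{theorem}

In \cite{BS} this group is denoted $\mathrm{pet}(S)$, where $S$ is a stack of $h$ orthants of rank $d$. From now on $d\geq2$ and $h\geq3$, and we write $X$ and $P$ when the indices are understood. The next lemma is known from the structure theory in \cite{BS}; we include the short proof.

\begin{lemma}\label{ea}
The group $P$ is elementary amenable.
\end{lemma}
\begin{proof}
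Let $P_j$ be the normal subgroup of elements supported on a finite union of boxes of dimension at most $j$. Thus $P_{-1}=1$ and $P_d=P$. Call two $j$-dimensional boxes equivalent if their intersection is $j$-dimensional, and call the classes $j$-germs. An element of $P$ is a translation on some member of each $j$-germ, so $P$ permutes the $j$-germs.

An element of $P_j$ moves only finitely many $j$-germs, so $P_j$ acts on them through a locally finite group. On the kernel of this action, recording the translation vector at every $j$-germ is a homomorphism to an abelian group. Its kernel is $P_{j-1}$.
\end{proof}

A \emph{ray of direction} $i\in[d]$ is an injective map $c\colon\N\to X$ with $c(n+1)=c(n)+e_i$ for all large $n$. Put $c^+(n)=c(n+1)$. The \emph{tails} of $c$ are the rays $c,c^+,c^{++},\dots$. Two rays have either a common tail or disjoint tails. If a point $y$ is not on a ray $c'$, there is a ray $c$ with $c(0)=y$ and $c^+=c'$.

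A \emph{site} is a point of $X$ or a ray. All points have the same \emph{type}, and the type of a ray is its direction. Sites are \emph{disjoint} if their underlying subsets of $X$ are. An injective piecewise translation carries each site in its domain to a site of the same type, because some tail of a ray lies in a single box of the domain. In particular, $P$ acts on the sites.

\begin{lemma}\label{trans}
The group $P$ is transitive on the tuples $(\sigma_1,\dots,\sigma_r)$ of pairwise disjoint sites of prescribed types. The stabilizer of a site is isomorphic to $P$, and hence finitely generated.
\end{lemma}
\begin{proof}
We claim that if $U$ is a finite disjoint union of sites, there is a bijective piecewise translation $X\to X\setminus U$. For a point $p$, translate $p+\N e_1$ by $e_1$ and fix the rest. For a straight ray $p+\N e_i$, choose $j\neq i$ and translate $p+\N e_i+\N e_j$ by $e_j$. In general $U$ is a finite disjoint union of points and straight rays. Remove one of them, and use the inverse bijection to carry the others to sites of $X$. Induction on the number of rays, and then on the number of points, proves the claim.

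Given two tuples of the same types, the parametrizations define a bijective piecewise translation between their unions. The claim gives one between the complements. This proves transitivity. The stabilizer of a site $\sigma$ fixes it pointwise, so it is the group of piecewise translations permuting $X\setminus\sigma$. By the claim it is isomorphic to $P$.
\end{proof}

\section{Ray extensions}\label{rays}

\begin{definition}
Let $K$ be a finitely presented group. For each $i\in[d]$, let $A_i$ be a finitely generated free group, possibly trivial, with homomorphisms $\varphi_i\colon A_i\to A_i$ and $\psi_i\colon A_i\to K$. Let $N$ be the group generated by symbols $k[y]$, for $k\in K$ and $y\in X$, and $a[c]$, for $a\in A_i$ and $c$ a ray of direction $i$, subject to these relations:
\begin{itemize}
\item[(W1)] the maps $k\mapsto k[y]$ and $a\mapsto a[c]$ are homomorphisms;
\item[(W2)] symbols at disjoint sites commute;
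\item[(W3)] $a[c]=\psi_i(a)[c(0)]\cdot\varphi_i(a)[c^+]$.
\end{itemize}
The group $P$ acts on $N$ by permuting the sites. The \emph{ray extension} of $K$ over $X$ defined by these data is $W=N\rtimes P$. Thus $g\,a[\sigma]\,g^{-1}=a[g\sigma]$ for $g\in P$.
\end{definition}

\begin{lemma}\label{fp}
The group $W$ is finitely presented.
\end{lemma}
\begin{proof}
Fix a finite presentation of $K$ and bases of the $A_i$. Let $V$ be the set of symbols $s[\sigma]$ in which $s$ is one of the chosen generators. Then $N$ is presented on $V$ by the relators of $K$ at each point, the relations (W2) for members of $V$, and the relations (W3) for basis elements $a$. Indeed, given (W1) and (W2), both sides of (W3) are homomorphisms in $a$.

By Lemma \ref{trans}, these relators form finitely many $P$-orbits, and $V$ consists of finitely many $P$-orbits with finitely generated stabilizers. Let $\F(V)$ be the free group on $V$. The group $\F(V)\rtimes P$ is obtained from $P$ by adding one generator for each orbit in $V$ and making it commute with generators of its stabilizer. It is therefore finitely presented, by Theorem \ref{BSthm}. Adding one relator from each orbit gives $W$.
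\end{proof}

Every homomorphism $\eta\colon K\to L$ induces a homomorphism
$$\widehat\eta\colon W\longrightarrow L^X\rtimes P$$
to the unrestricted wreath product. It is the identity on $P$. It sends $k[y]$ to the function with value $\eta(k)$ at $y$, and $a[c]$ to the function with value $\eta\psi_i\varphi_i^n(a)$ at $c(n)$, all other values being $1$. These functions clearly satisfy (W1)--(W3).

Taking $\eta=\mathrm{id}$, we obtain a \emph{value} $g(y)\in K$ for each $g\in N$ and $y\in X$. We have
\begin{equation}\label{conj}
g^{-1}\,k[y]\,g=\bigl(k^{g(y)}\bigr)[y]\qquad(g\in N,\ k\in K,\ y\in X).
\end{equation}
It suffices to check this when $g$ is a symbol. For a symbol at a point it is clear. For $g=a[c]$, apply (W3) repeatedly until the remaining tail of $c$ avoids $y$.

\begin{lemma}\label{quot}
Let $\pi\colon W\to Q$ be an epimorphism. Fix a point $p$, and a ray $c_i$ of each direction $i$.
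\begin{itemize}
\item[(i)] If $\pi(K[p])$ and all the groups $\pi(A_i[c_i])$ lie in $\E(H)$, then $Q\in\E(H)$.
\item[(ii)] If $g\in N$ and $\pi(g)$ is central in $Q$, then $\pi(g(y)[p])$ is central in $\pi(K[p])$ for every $y\in X$.
\item[(iii)] If $a\in A_i$ and $\pi(a[c_i])$ is central in $Q$, then $\pi(\varphi_i^n(a)[c_i])$ and $\pi(\psi_i\varphi_i^n(a)[p])$ are central in $Q$ for all $n\geq0$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) The subgroup $N_0$ generated by all the $K[y]$ is normal in $W$, by \eqref{conj}. Its image is generated by pairwise commuting conjugates of $\pi(K[p])$, so $\pi(N_0)\in\E(H)$.

For a ray $c$ of direction $i$, let $B_c$ be the image of $A_i[c]$ in $\pi(N)/\pi(N_0)$. These groups lie in $\E(H)$ and generate $\pi(N)/\pi(N_0)$. By (W3), $B_c\leq B_{c^+}$. Given finitely many rays, we can choose a tail of each so that any two chosen tails are equal or disjoint. Hence every finitely generated subgroup of $\pi(N)/\pi(N_0)$ lies in a group generated by finitely many pairwise commuting $B_c$. So $\pi(N)/\pi(N_0)\in\E(H)$. Finally, $Q/\pi(N)$ is a quotient of $P$, and Lemma \ref{ea} applies.

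(ii) By \eqref{conj}, $\pi(g(y)[y])$ is central in $\pi(K[y])$. Conjugate by an element of $P$ taking $y$ to $p$.

(iii) Put $\zeta=\pi(a[c_i])$. By transitivity, $\pi(a[c])=\zeta$ for every ray $c$ of direction $i$. Hence (W3) gives
\begin{equation}\label{split}
\pi(\psi_i(a)[y])\cdot\pi(\varphi_i(a)[c'])=\zeta
\end{equation}
whenever $c'$ has direction $i$ and avoids $y$. Any two points are avoided by a common such ray, so the first factor does not depend on $y$. It therefore commutes with $\pi(P)$. It also commutes with the image of any symbol, since $y$ can be chosen off the site of that symbol. So the first factor in \eqref{split} is central, and then so is the second. Now use induction on $n$.
\end{proof}

\section{Recursive injections as first return maps}\label{mach}

\begin{proposition}\label{return}
Let $\theta$ be an injective partial recursive map from $Z=\N^m$ to itself. There are $d>m$, $h\geq3$ and $\mu\in P_{d,h}$ with the following property. Identify $Z$ with $Z\times\{0\}^{d-m}\times\{1\}\subset X_{d,h}$. Then, for every $z\in\dom\theta$, the sequence $\mu z,\mu^2z,\dots$ meets $Z$, and its first term in $Z$ is $\theta(z)$.
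\end{proposition}
\begin{proof}
\emph{The machine.} Take a counter machine computing $\theta$ \cite{Min}, with $d-1\geq m$ counters. An instruction either increments a counter, or tests a counter for zero, decrements it if it is positive, and branches accordingly. We arrange that no instruction leads to the initial state $q_0$, and that the halting state $q_1\neq q_0$ has no instruction. Started in state $q_0$ with counters $(z,0,\dots,0)$, the machine halts if and only if $z\in\dom\theta$, and then its counters are $(\theta(z),0,\dots,0)$.

Add a $d$-th counter, the \emph{clock}, which is incremented at every step. Then add one new move: in state $q_1$, if the clock is positive, decrement it and stay in $q_1$. The resulting transition map $f$ is a piecewise translation on the set $Y=\N^d\times\{\text{states}\}$ of configurations. Let $\inp(z)$ and $\out(z)$ be the configurations with counters $(z,0,\dots,0)$ and states $q_0$ and $q_1$ respectively. Then $\inp(z)$ has no preimage and $\out(z)\notin\dom f$. The $f$-orbit of $\inp(z)$ reaches $\out(z')$ if and only if $\theta(z)=z'$.

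\emph{The traversal.} Partition $\dom f$ into finitely many boxes on which $f$ is a translation, and order them so that the box of the new move comes first. Call the elements of $f^{-1}(y)$ the \emph{children} of $y$. Each box contains at most one of them, so the children of $y$ are ordered. The \emph{descendants} of $y$ are $y$ and its iterated preimages.

If $y$ is not in state $q_1$, then neither are its descendants, and the clock decreases with each generation. So they form a finite tree. This applies to every child that is not a first child.

Define a partial map $\nu$ on $Y\times\{\downarrow,\uparrow\}$ by
\begin{align*}
\nu(y,\downarrow)&=\begin{cases}(y',\downarrow)&\text{if $y'$ is the first child of $y$,}\\ (y,\uparrow)&\text{if $y$ has no children,}\end{cases}\\
\nu(y,\uparrow)&=\begin{cases}(y',\downarrow)&\text{if $y'$ is the child of $f(y)$ that follows $y$,}\\ (f(y),\uparrow)&\text{if $y$ is the last child of $f(y)$.}\end{cases}
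\end{align*}
It is undefined at $(y,\uparrow)$ when $y\notin\dom f$. The four cases are injective and have disjoint images, so $\nu$ is injective. It is a piecewise translation, because $y$ has a child in a box $B$ of the partition exactly when $y$ lies in the box $f(B)$.

If the descendants of $y$ form a finite tree, induction shows that $\nu$ leads from $(y,\downarrow)$ to $(y,\uparrow)$ through descendants of $y$. Consequently, for every $y\in\dom f$, it leads from $(y,\uparrow)$ to $(f(y),\uparrow)$ through descendants of $f(y)$. For $z\in\dom\theta$ we thus obtain a $\nu$-path
\begin{equation}\label{path}
(\inp(z),\uparrow)\longrightarrow\cdots\longrightarrow(\out(\theta(z)),\uparrow)
\end{equation}
through descendants of $\out(\theta(z))$. This path contains no point $(\inp(z'),\downarrow)$. Otherwise $\theta(z')=\theta(z)$, so $z'=z$, and the path would be periodic. That is impossible, since $\nu$ is undefined at its last point.

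\emph{The permutation.} Add a new sheet containing $Z$, and call the enlarged set $Y'$. Delete the points $(\inp(z),\downarrow)$, $z\in Z$, from the domain of $\nu$, and put
$$\nu(z)=(\inp(z),\uparrow),\qquad \nu(\out(z),\uparrow)=z\qquad(z\in Z).$$
The new $\nu$ is an injective piecewise translation, and the paths \eqref{path} are intact. So its first return to $Z$ from $z\in\dom\theta$ is $\theta(z)$. Finally, define $\mu$ on $Y'\times\{+,-\}$ by
$$\mu(y,+)=\begin{cases}(\nu y,+)&\text{if }y\in\dom\nu,\\(y,-)&\text{otherwise,}\end{cases}\qquad
\mu(y,-)=\begin{cases}(\nu^{-1}y,-)&\text{if }y\in\operatorname{im}\nu,\\(y,+)&\text{otherwise.}\end{cases}$$
This is a bijective piecewise translation. Number the sheets so that $Z\times\{+\}$ lies in the first one.
\end{proof}

\section{The embedding theorem}\label{emb}

Write $H=\F/R$, where $\F$ is free on $x_1,\dots,x_k$ and the normal subgroup $R$ is recursively enumerable. We form three successive ray extensions. The first turns centrality of certain elements into the relations of $H$. The second encodes these elements in the relators of $\Z\wr\Z$. The third makes all those relators central by means of a single relation.

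In $X_{2,3}$ fix a point $p$ and the three disjoint rays $b_j(n)=((n,0),j)$, $j\in[3]$, of direction $1$.

\subsection{The first extension}
Let $K$ be the ray extension of $\F$ over $X_{2,3}$ with $A_1=\F$, $\varphi_1=\psi_1=\mathrm{id}$ and $A_2=1$. Let $\rho\in P_{2,3}$ permute the sheets cyclically, so that $\rho b_j=b_{j+1}$ with indices modulo $3$. For $w\in\F$ we have $\rho^{w[b_1]}=w[b_1]^{-1}w[b_2]\,\rho$, and therefore
\begin{equation}\label{kappa}
\kappa(w):=\bigl[\rho^{w[b_1]},\rho\bigr]=w[b_1]^{-1}\,w[b_2]^{-1}\,w[b_3]^{2}.
\end{equation}
The following lemma is a form of the Eilenberg swindle.

\begin{lemma}\label{swindle}
Let $\pi\colon K\to Q$ be an epimorphism such that $\pi(\kappa(w))$ is central for all $w\in R$. Then $\pi(R[p])=1$ and $Q\in\E(H)$.
\end{lemma}
\begin{proof}
Let $w\in R$. Choose a point $y$ off the three rays, and let $b$ be the ray with $b(0)=y$ and $b^+=b_1$. By Lemma \ref{trans}, some $g\in P_{2,3}$ takes $(b_1,b_2,b_3)$ to $(b,b_2,b_3)$. Since $w[b]=w[y]\,w[b_1]$, formula \eqref{kappa} gives
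$$g\,\kappa(w)\,g^{-1}=w[y]^{-1}\kappa(w).$$
Hence $\pi(w[y])=1$, and by conjugation $\pi(w[p])=1$. So $\pi(\F[p])$ is a quotient of $H$.

The last two factors in \eqref{kappa} commute with $\F[b_1]$, so $\pi(w[b_1])$ is central in $\pi(\F[b_1])$. Thus $\pi(\F[b_1])$ is a central extension of a quotient of $H$. Now apply Lemma \ref{quot}(i).
\end{proof}

\subsection{The second extension}
Put $m=2k+1$, and define elements of $K$ by
$$g_i=x_i[b_1],\qquad g_{k+i}=x_i^{-1}[b_1]\quad(i\in[k]),\qquad g_m=\rho.$$
Recursively list all words $w_0,w_1,\dots$ that represent elements of $R$, allowing repetitions. Write them in the alphabet $[2k]$, with $i$ for $x_i$ and $k+i$ for $x_i^{-1}$. Using the letter $m$ as a separator, form the recursive infinite word
$$\xi_0\xi_1\xi_2\cdots=m\,w_0\,m\,w_1\,m\,w_2\cdots.$$

In $Z=\N^m$ consider the disjoint rays $c_i(n)=(n+1)e_i$, $i\in[m]$, and the points
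$$y_t=c_{\xi_t}\bigl(|\{s<t:\xi_s=\xi_t\}|\bigr)\qquad(t\in\N).$$
These points are distinct, and they include every point of $c_m$. The map $\theta\colon y_t\mapsto y_{t+1}$ is injective and partial recursive. Let $\mu\in P_{d,h}$ be given by Proposition \ref{return}.

Let $\Gamma$ be the ray extension of $K$ over $X_{d,h}$ with the following data. For $i\leq m$, the group $A_i=\langle s_i\rangle$ is infinite cyclic, $\varphi_i=\mathrm{id}$ and $\psi_i(s_i)=g_i$. For $i>m$, the group $A_i$ is trivial. In $\Gamma$ put
$$a=s_m[c_m],\qquad v=s_1[c_1]\cdots s_{2k}[c_{2k}],\qquad u=\mu v^{-1},$$
and let $a_n=u^nau^{-n}$ and $\ell_n=[a_n,a]$. The elements $a,v,a_n,\ell_n$ lie in the normal subgroup $N$ of $\Gamma$, so they have values in $K$.

\begin{lemma}\label{values}
We have $\{\ell_n(y):n\geq1,\ y\in X_{d,h}\}=\{\kappa(w):w\in R\}$.
\end{lemma}
\begin{proof}
The value of $a$ is $\rho$ on $c_m$ and $1$ elsewhere. The value of $v$ is $g_i$ on $c_i$, for $i\leq2k$, and $1$ elsewhere. From $a_{n+1}(\mu y)=a_n(y)^{v(y)}$ we get
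$$a_n(\mu^ny)=a(y)^{v(y)v(\mu y)\cdots v(\mu^{n-1}y)}.$$
So $\ell_n(\mu^ny)=1=\kappa(1)$ unless both $y$ and $\mu^ny$ lie on $c_m$.

Suppose that $y=c_m(j)=y_t$ and $\mu^ny=c_m(j')$. The forward orbit of $y$ meets $Z$ exactly in $y_t,y_{t+1},\dots$, in this order. Hence $j'>j$, and the exponent above equals $(w_j\cdots w_{j'-1})[b_1]$. Therefore
$$\ell_n(\mu^ny)=\kappa(w_j\cdots w_{j'-1}).$$
For every $j$ some $n$ gives $j'=j+1$, so every $\kappa(w_j)$ occurs.
\end{proof}

\subsection{The third extension}
Let $A$ be free on $\alpha,\tau$. Put $\alpha_n=\tau^n\alpha\tau^{-n}$ and $r=[\alpha_1,\alpha_0]$. Define $\varphi\colon A\to A$ by $\varphi(\alpha)=\alpha_0\alpha_1$ and $\varphi(\tau)=\tau$. Let $M$ be the normal closure of the elements $[\alpha_n,\alpha_0]$, $n\geq1$, so that $A/M=\Z\wr\Z$.

\begin{lemma}[after Baumslag \cite{Bau1}]\label{baum}
The subgroup $M$ is the normal closure of $\{\varphi^n(r):n\geq0\}$.
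\end{lemma}
\begin{proof}
Call this normal closure $M'$. Since $r\in M$ and $\varphi(M)\leq M$, we have $M'\leq M$.

Conversely, suppose that modulo $M'$ the elements $\alpha_i,\alpha_j$ commute whenever $|i-j|\leq n$. This is true for $n=1$. Since $\varphi(M')\leq M'$, the elements $\varphi(\alpha_0)=\alpha_0\alpha_1$ and $\varphi(\alpha_n)=\alpha_n\alpha_{n+1}$ commute modulo $M'$. Now $\alpha_1$ commutes with $\alpha_n\alpha_{n+1}$, so $\alpha_0$ does too. As $\alpha_0$ commutes with $\alpha_n$, it commutes with $\alpha_{n+1}$. Conjugating by powers of $\tau$ completes the induction.
\end{proof}

Define $\psi\colon A\to\Gamma$ by $\psi(\alpha)=a$ and $\psi(\tau)=u$, so that $\psi([\alpha_n,\alpha_0])=\ell_n$. Let $W$ be the ray extension of $\Gamma$ over $X_{2,3}$ with $(A_1,\varphi_1,\psi_1)=(A,\varphi,\psi)$ and $A_2=1$. Put
$$G=W/\langle\!\langle\,r[b_1]\,\rangle\!\rangle.$$

\begin{proof}[Proof of Theorem \ref{A}]
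By Lemma \ref{fp}, the groups $K$, $\Gamma$, $W$ and $G$ are finitely presented. Let $\pi\colon W\to G$ be the projection and fix $p'\in X_{d,h}$. Define homomorphisms from $\Gamma$, $K$ and $\F$ to $G$ by
$$\pi_\Gamma(\gamma)=\pi(\gamma[p]),\qquad \pi_K(g)=\pi_\Gamma(g[p']),\qquad \iota(w)=\pi_K(w[p]).$$

\emph{Step 1: $R\leq\ker\iota$ and $G\in\E(H)$.}
The elements $\beta\in A$ for which both $\pi(\beta[b_1])$ and $\pi_\Gamma(\psi(\beta))$ are central in $G$ form a normal subgroup of $A$. Since $\pi(r[b_1])=1$, this subgroup contains every $\varphi^n(r)$, by Lemma \ref{quot}(iii). By Lemma \ref{baum} it contains $M$. Hence every $\pi_\Gamma(\ell_n)$ is central. Moreover $\pi(A[b_1])$ is a central extension of a quotient of $\Z\wr\Z$, so it is solvable.

Apply Lemma \ref{quot}(ii) to $\pi_\Gamma\colon\Gamma\to\pi_\Gamma(\Gamma)$. Together with Lemma \ref{values}, it shows that $\pi_K(\kappa(w))$ is central in $\pi_K(K)$ for all $w\in R$. Lemma \ref{swindle} now gives $\iota(R)=1$ and $\pi_K(K)\in\E(H)$. The groups $A_i$ used for $\Gamma$ are cyclic, so $\pi_\Gamma(\Gamma)\in\E(H)$ by Lemma \ref{quot}(i). The same lemma, applied to $\pi$, gives $G\in\E(H)$.

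\emph{Step 2: $\ker\iota\leq R$.}
Let $\eta_0\colon\F\to H$ be the projection. As in Section \ref{rays}, form the homomorphisms $\eta_1=\widehat{\eta_0}$ on $K$, $\eta_2=\widehat{\eta_1}$ on $\Gamma$, and $\eta_3=\widehat{\eta_2}$ on $W$.

By \eqref{kappa}, $\eta_1$ kills $\kappa(w)$ for all $w\in R$. By Lemma \ref{values}, $\eta_2$ kills every $\ell_n$, so $\eta_2\psi(M)=1$. The value of $\eta_3(r[b_1])$ at $b_1(n)$ is $\eta_2\psi\varphi^n(r)=1$. Hence $\eta_3$ factors through $G$.

If $\iota(w)=1$, then $\eta_3(w[p][p'][p])=1$. Evaluating this function successively at $p$, $p'$ and $p$ gives $\eta_0(w)=1$. So $\iota$ induces an embedding of $H$ in $G$.

\emph{Step 3: effectiveness.}
Fix $k$, and let $R_j$ be the normal closure of the $j$-th recursively enumerable set of words. Carry out the second construction for all $j$ at once in $Z=\N^{m+1}$, using for $R_j$ the rays
$$c^j_i(n)=(n+1)e_i+je_{m+1}.$$
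The union of the resulting maps $\theta$ is a single injective partial recursive map. So $d$, $h$, $\mu$ and a finite presentation of $\Gamma$ can be fixed independently of $j$, and the preceding proofs are unchanged.

Only the elements $a$ and $u$ depend on $j$. To write them as words, we need elements of $P_{d,h}$ carrying $c^0_i$ to $c^j_i$. These exist by Lemma \ref{trans}. They can be found by search, since one can decide whether an explicit piecewise translation takes one given straight ray to another. In the presentation of $W$ from Lemma \ref{fp}, the words for $a$ and $u$ are substituted into the two relators (W3), and everything else is fixed. This yields a presentation of $G$ computably from $j$.

Finally, a finitely generated subgroup of a finitely presented group is recursively presented, and the three properties named in the theorem pass to subgroups. This gives the ``only if'' statements.
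\end{proof}

\section{Computable F\o lner sets}\label{comp}

An algorithm sees only finitely many relators before it outputs a set, and later relators may identify elements of that set. We therefore look for sets that remain F\o lner in every quotient. The next proof is Petridis's argument for \cite[Proposition 2.1]{Pet}, run with a random order.

\begin{lemma}\label{petridis}
Let $T$ and $\Omega$ be non-empty finite subsets of a group $H$, with $1\in T$, and put $\lambda=|T\Omega|/|\Omega|$. Suppose that $|T\Omega'|\geq\lambda|\Omega'|$ for all $\Omega'\subset\Omega$. Then every homomorphism $q$ defined on $H$ satisfies
$$|q(T\Omega)|\leq\lambda\,|q(\Omega)|.$$
\end{lemma}
\begin{proof}
Let $L=\ker q$. Order the finite set $C=L\cap(T\Omega)^{-1}(T\Omega)$ uniformly at random, and let $C^-$ be the set of elements that precede $1$. For $B\subset T\Omega$ put $B^*=B\setminus BC^-$.

An element $y\in B$ lies in $B^*$ exactly when $1$ comes first in the subset $B^{-1}y\cap L$ of $C$. This subset has $|B\cap yL|$ elements. Hence the expected size of $B^*$ is
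$$\sum_{y\in B}\frac1{|B\cap yL|}=|q(B)|.$$

The set $\Omega'=\Omega\setminus\Omega^*$ lies in $\Omega C^-$. So $T\Omega'$ is a subset of $T\Omega$ disjoint from $(T\Omega)^*$, and
$$|(T\Omega)^*|\leq|T\Omega|-|T\Omega'|\leq\lambda|\Omega|-\lambda|\Omega'|=\lambda|\Omega^*|.$$
Take expectations.
\end{proof}

\begin{theorem}\label{alg}
There is an algorithm with the following behaviour. Its input is $n\geq1$ and a recursive presentation of a group $H$ on a finite set $S$. Put $T=S\cup\{1\}$. The algorithm halts if and only if some non-empty finite $\Omega\subset H$ satisfies
\begin{equation}\label{small}
|T\Omega|\leq(1+1/n)\,|\Omega|.
\end{equation}
In that case it outputs a finite set of words whose image in $H$ is such a set.
\end{theorem}
\begin{proof}
Write $H=\F(S)/R$. Let $E\subset\F(S)$ be finite and non-empty, and let $\sim$ be an equivalence relation on $TE$. Call $\sim$ \emph{bad} if its number of classes exceeds $1+1/n$ times the number of classes that meet $E$.

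Let $H_\sim$ be the quotient of $H$ obtained by imposing $y=y'$ whenever $y\sim y'$. Call $\sim$ \emph{refutable} if two inequivalent elements of $TE$ are equal in $H_\sim$. Refutability is semi-decidable, and $TE$ carries finitely many equivalence relations. The algorithm searches through all $E$ in parallel. It outputs the first one for which it has refuted every bad relation.

Equality in $H$ defines a relation on $TE$ that is not refutable. So if $E$ is output, this relation is not bad, and the image of $E$ satisfies \eqref{small}.

Conversely, suppose that some set satisfies \eqref{small}. Among its non-empty subsets choose $\Omega$ minimizing $|T\Omega|/|\Omega|$, and let $E$ be a finite set of words with image $\Omega$. A relation $\sim$ on $TE$ that is not refutable coincides with equality in $H_\sim$. By Lemma \ref{petridis} it is not bad. So every bad relation on $TE$ is refutable, and the search halts.
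\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
For $s\in S$ we have $|\Omega\setminus s\Omega|=|s\Omega\setminus\Omega|\leq|T\Omega|-|\Omega|$. So a set satisfying \eqref{small} is $n$-F\o lner. Conversely, an $n|S|$-F\o lner set satisfies \eqref{small}. Thus $H$ is amenable if and only if the algorithm of Theorem \ref{alg} halts for every $n$, and in that case it computes F\o lner sets.
\end{proof}

\section{F\o lner functions of finitely presented groups}\label{fol}

We say that two elements $g_1,g_2$ of a group have \emph{girth greater than $m$} if no non-empty reduced word of length at most $m$ in $g_1^{\pm1},g_2^{\pm1}$ is trivial.

\begin{lemma}\label{girth}
If $g_1,g_2\in G$ have $S$-length at most $L$ and girth greater than $m$, then $F_{G,S}(2L)>m$.
\end{lemma}
\begin{proof}
Let $\Omega\subset G$ with $1\leq|\Omega|\leq m$. Join $\omega$ to $g_i\omega$ whenever both lie in $\Omega$. A cycle in this graph would spell a trivial reduced word of length at most $m$. So the graph is a forest and has fewer than $|\Omega|$ edges. Hence $|\Omega\setminus g_i\Omega|>|\Omega|/2$ for some $i$. On the other hand, a $2L$-F\o lner set satisfies $|\Omega\setminus g_i\Omega|\leq L\cdot|\Omega|/(2L)=|\Omega|/2$.
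\end{proof}

The groups in the next lemma are diagonal products of the kind studied in \cite{BZ}.

\begin{lemma}\label{Hf}
From an index of a partial recursive function $f$ on $\N$ one can compute a recursive presentation of a group $H_f=\langle a,b,t\rangle$ with these properties.
\begin{itemize}
\item[(i)] If $f$ is total, then $H_f$ is elementary amenable, and for each $n$ the pair $a,\ t^{-n}bt^n$ has girth greater than $f(n)$.
\item[(ii)] If $f$ is not total, then $H_f$ has a non-abelian free subgroup.
\end{itemize}
\end{lemma}
\begin{proof}
If $f(n)$ is defined, let $D_n$ be the free nilpotent group of class $f(n)+1$ on two generators $a_n,b_n$. Otherwise let $D_n$ be free on $a_n,b_n$. The trivial words of $D_n$ are recursively enumerable, uniformly in $n$ and in the index of $f$.

When $f(n)$ is defined, the pair $a_n,b_n$ has girth greater than $f(n)$. Indeed, under the Magnus expansion $x_i\mapsto1+X_i$, a non-trivial reduced word $x_{i_1}^{n_1}\cdots x_{i_j}^{n_j}$ with $j$ syllables has coefficient $n_1\cdots n_j\neq0$ at $X_{i_1}\cdots X_{i_j}$. So it survives in the free nilpotent group of class $j$.

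Let $H_f\leq\prod_{n\in\N}(D_n\wr\Z)$ be generated by the following elements. In the $n$-th factor, $a$ is $a_n$ at position $0$, $b$ is $b_n$ at position $n$, and $t$ is the shift. In that factor, $a$ and $t^{-n}bt^n$ are the generators of the copy of $D_n$ at position $0$. This proves (ii) and the girth statement in (i).

Fix $l$, and consider the elements $t^jat^{-j}$ and $t^jbt^{-j}$ with $|j|\leq l$. In each factor with $n>2l$ they sit at distinct positions, so they form a basis of a free abelian group. Hence a word of length $l$ is trivial in $H_f$ if and only if its exponent sum in $t$ is zero and it is trivial in the factors with $n\leq2l+1$. This condition is recursively enumerable, uniformly in $f$.

If $f$ is total, the same elements generate a nilpotent subgroup of $H_f$. Then $H_f$ is (locally nilpotent)-by-cyclic, and so it is elementary amenable.
\end{proof}

Let $G_f$ be the finitely presented group obtained from $H_f$ by Theorem \ref{A}.

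\begin{proof}[Proof of Theorem \ref{B}]
Put $f(n)=\max\{g(j):j\leq n^2\}$ and $G=G_f$. This group is elementary amenable. Let $G'\geq G$ have a finite generating set $S$, and let $L$ bound the $S$-lengths of $a,b,t$. Lemmas \ref{girth} and \ref{Hf} give
$$F_{G',S}\bigl(2L(2n+1)\bigr)>f(n).$$
For large $j$, the number $n=\lceil\sqrt j\,\rceil$ satisfies $2L(2n+1)\leq j\leq n^2$. F\o lner functions are non-decreasing, so $F_{G',S}(j)>f(n)\geq g(j)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
A presentation defines an amenable group if and only if the algorithm of Theorem \ref{alg} halts on it for every $n$. This is a $\Pi^0_2$ condition.

The groups $H_f$ all have three generators, so a finite presentation of $G_f$ is computable from an index of $f$. The group $G_f$ is elementary amenable if $f$ is total, and has a non-abelian free subgroup otherwise. The set of indices of total functions is $\Pi^0_2$-complete.
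\end{proof}

\begin{proof}[Proof of the Corollary]
(i) By \cite[Theorem A]{Cav}, some recursive function $g$ eventually dominates the F\o lner function of each member of the family. The group given by Theorem \ref{B} for this $g$ embeds in none of them.

(ii) We express amenability by the $\Pi^0_2$ sentence in the preceding proof. The finite presentations for which $\mathsf T$ proves this sentence form a recursively enumerable family, and they all define amenable groups. Apply (i).
\end{proof}

\section{Questions and final remarks}\label{fin}

The group $G$ of Theorem \ref{A} contains $P_{2,3}$, and hence every finite group. So it is never solvable.

\begin{que}
Does every recursively presented solvable group embed in a finitely presented solvable group?
\end{que}

Our argument determines $G$ only up to certain central extensions, and we make no claim about its word problem.

\begin{que}
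Does every finitely generated amenable group with solvable word problem embed in a finitely presented amenable group with solvable word problem?
\end{que}

By Theorem \ref{B} and \cite[Theorem A]{Cav}, a function is eventually dominated by the F\o lner function of some finitely presented amenable group if and only if it has a recursive upper bound. This does not describe the F\o lner functions themselves.

\begin{que}
Which functions are asymptotically equivalent to the F\o lner function of a finitely presented group?
\end{que}

\end{document}
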